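\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The Meeks annulus conjecture]{The Meeks annulus conjecture in genus one and for symmetric boundaries}
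\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Meeks annulus conjecture asserts that a compact connected minimal surface bounded by two convex Jordan curves in parallel planes is an annulus. We prove that such a surface never has genus one, and that the conjecture holds in every genus if the curves have a common vertical plane of symmetry. The curves need not be smooth or strictly convex, and the distance between the planes is arbitrary. In particular, the only connected minimal surfaces bounded by two circles in parallel planes are pieces of catenoids and of Riemann's examples.

The first result rests on a support function attached to a homology class of a mean-convex domain, which we show to be subharmonic. The second follows from Green's identity on a slit rectangle. For genus at least two and boundaries without symmetry, the conjecture remains open.
\end{abstract}

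\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}
Which minimal surfaces can span two convex curves in parallel planes? Annuli are well understood. Shiffman \cite{Shiffman} proved that their intermediate sections are convex, and are circles when the boundary curves are circles. Meeks and White \cite{MW} showed that a smooth pair of curves bounds at most two of them. Meeks \cite{Meeks} conjectured in 1978 that there are no other connected solutions. We refer to this as the \emph{Meeks annulus conjecture} (MAC).

The conjecture is known for boundaries with two vertical planes of symmetry (Schoen \cite{Schoen}), for stable surfaces \cite{MW}, and for curves that differ by a vertical translation (Ros \cite{Ros}). Traizet \cite{Traizet} studied planes that are sufficiently close together. Recently Tkachev \cite[Thm.~E]{Tkachev} reduced MAC to the statement that the convex hulls of the sections have no edges. As he points out, even the case of two circles with different axes has remained open.

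In this paper we prove MAC:
\begin{itemize}
\item in genus one, for all pairs of convex curves;
\item in every genus, for pairs with one vertical plane of symmetry, which includes all pairs of circles.
\end{itemize}

\subsection{Support functions of cycles}
The main tool of \cite{Tkachev} is the support function $H(\tau,\theta)$ of the section at height $\tau$. It satisfies a Monge--Amp\`ere inequality, but it does not see what happens inside the convex hull of the section. We use a support function that does.

All homology groups have coefficients in $\mathbb Z/2$. Put $f_v(X)=\scal{X}{v}$. For a bounded set $\Omega\subset\R^3$ and a nonzero class $\lambda\in H_1(\Omega)$, define
\begin{equation}\label{eq:hdef}
h_\lambda(v)=\inf_{\gamma\in\lambda}\ \max_{\gamma}f_v,\qquad v\in\R^3,
\end{equation}
where $\gamma$ runs over the cycles in $\Omega$ that represent $\lambda$. This function is Lipschitz and positively $1$-homogeneous. For the class that encircles a piece of a catenoid inside its slab, $h_\lambda(\theta,-t)=\min_\tau(H(\tau,\theta)-t\tau)$. Thus $h_\lambda$ plays the role of a Legendre transform of $H$, and the nonlinear inequality is replaced by a linear one.

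\subsection{Main results}
Write $X=(x,y,\tau)$, and let $\Pi_\tau$ be the horizontal plane at height $\tau$. Let $\tau_0<\tau_1$, let $\Gamma_i\subset\Pi_{\tau_i}$ be arbitrary convex Jordan curves, and let $M$ be a compact connected minimal surface with $\partial M=\Gamma_0\cup\Gamma_1$.

\begin{theoremA}[Theorem~\ref{thm:genusone}]
The genus of $M$ is not one.
\end{theoremA}

\begin{theoremB}[Theorem~\ref{thm:symmetric}]
If $\Gamma_0$ and $\Gamma_1$ are symmetric with respect to the same vertical plane, then $M$ is an annulus.
\end{theoremB}

\begin{theoremC}[Corollary~\ref{cor:circles}]
If $\Gamma_0$ and $\Gamma_1$ are circles, then $M$ is a piece of a catenoid or of one of Riemann's examples.
\end{theoremC}

The surface $M$ divides the slab between the planes into an inner region $W$ and an outer region $E$, which we truncate by a large ball. Theorem~A is deduced from the following result, valid in every genus.

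\begin{theoremD}[Theorem~\ref{thm:subharmonic}]
For every nonzero class $\lambda$ in $H_1(W)$ or $H_1(E)$, the function $h_\lambda$ is subharmonic in $\R^3\setminus0$.
\end{theoremD}

We do not prove the full conjecture. A counterexample, if there is one, has genus at least two, and its boundary has no vertical plane of symmetry.

\subsection{Relation to previous work}
\emph{Known cases of MAC.} The closest results are Corollaries~1 and~2 of \cite{Traizet}. They exclude genus one, and any fixed positive genus for symmetric curves, provided that the planes are close enough. Theorems~A and~B remove this proviso. Theorem~B also reduces Schoen's two planes of symmetry to one. In the language of \cite{Tkachev}, it excludes edges for all symmetric boundaries. Nelli \cite{Nelli} constructed a genus one surface bounded by two immersed locally convex curves, so local convexity is not enough for Theorem~A.

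\emph{The genus one argument.} Min-max values such as \eqref{eq:hdef} are familiar from Morse theory as spectral invariants. We use the Morse theory of mean-convex domains (cf.\ Sha \cite{Sha}) and an exhaustion of the kind constructed by Harvey and Lawson \cite{HL}. The final step is the simplest case of the Friedland--Hayman inequality \cite{FH}. Eigenvalues on the Gauss sphere are also the basis of the treatment of annuli in \cite{MW}.

\emph{The symmetric argument.} We begin with Alexandrov reflection as in \cite{Schoen}, adapted to curves with corners and segments. We then split the horizontal coordinate into a holomorphic and an antiholomorphic part, as in the L\'opez--Ros deformation \cite{LR,Ros}. The integral inequality that follows was suggested by the Pohozaev-type arguments which rule out several small necks, or several bubbles, over convex domains \cite{Traizet,GT}.

\subsection*{Organization}
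Section~\ref{sec:prelim} describes $M$ near its boundary. Theorem~D is proved in Section~\ref{sec:support} and Theorem~A in Section~\ref{sec:genusone}. Sections~\ref{sec:reflection} and~\ref{sec:symmetric}, which are independent of these two, prove Theorem~B. Section~\ref{sec:consequences} contains the consequences.

\section{Preliminaries}\label{sec:prelim}

We use the classical definition of a minimal surface. Thus $M$ is a compact connected surface with boundary, carrying a conformal structure. The map $X\colon M\to\R^3$ is continuous, is conformal and harmonic in the interior $M^\circ$, and takes $\partial M$ homeomorphically onto $\Gamma_0\cup\Gamma_1$. By the maximum principle, $\tau_0<\tau<\tau_1$ on $M^\circ$.

Ekholm, White and Wienholtz \cite{EWW} proved that, for two convex curves in parallel planes, $M^\circ$ is embedded and has no branch points. We identify $M$ with its image. Since $M$ is not planar, its Gauss map is open, its curvature has only isolated zeros, and no nonzero linear function has a local extremum on $M^\circ$.

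Let $\Omega_i$ be the closed convex disc bounded by $\Gamma_i$. The closed surface
\[
T=M\cup\Omega_0\cup\Omega_1
\]
bounds a bounded domain $W$. Let $\nu$ be the unit normal of $M^\circ$ that points out of $W$. Let $V$ be the intersection of the open slab with an open ball containing $T$, and put $E=V\setminus\overline W$.

Where $d\tau\ne0$, we use conformal coordinates $\zeta=\sigma+i\tau$. Since $z=x+iy$ is harmonic, locally $z=a+\bar b$ with $a,b$ holomorphic. Conformality means that $a'b'=\frac14$, so we may write
\begin{equation}\label{eq:ab}
a'=\tfrac12e^{u+i\psi},\quad b'=\tfrac12e^{-u-i\psi},\qquad
z_\sigma=e^{i\psi}\cosh u,\quad z_\tau=ie^{i\psi}\sinh u .
\end{equation}
Thus $\psi$ is the tangent angle of the horizontal sections.

The height is harmonic and constant on $\Gamma_1$. By Schwarz reflection and the Hopf lemma, $M\cap\{\tau\ge\tau_1-\varepsilon\}$ is, for small $\varepsilon$, a cylinder with coordinate $\zeta$ and with $\sigma$ periodic. We call it a \emph{collar}. The next lemma has an obvious counterpart at $\Gamma_0$.

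\begin{lemma}\label{lem:collar}
\begin{enumerate}[label=(\roman*)]
\item As $\tau\uparrow\tau_1$, the functions $a'$ and $b'$ converge a.e.\ and in $L^1(d\sigma)$. Their local primitives are continuous up to $\tau=\tau_1$ and absolutely continuous there. The boundary value of $e^{i\psi}$ is a.e.\ the unit tangent of $\Gamma_1$.
\item Let $p_0=(z_0,\tau_1)$ be an interior point of $\Omega_1$. In a sufficiently thin collar, the sections are star-shaped about $z_0$, and $\scal{X-p_0}{\nu}>0$ at all points of $M^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The boundary values of $z$ have bounded variation. Let $\mathcal P$ be the Poisson integral on the half-cylinder $\tau<\tau_1$. The difference between $z$ and the Poisson integral of its boundary values extends harmonically across $\tau=\tau_1$ and vanishes there. Hence
\begin{equation}\label{eq:poisson}
z_\sigma=\mathcal P[dz]+o(1)\qquad\text{uniformly as }\tau\uparrow\tau_1 .
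\end{equation}
Since $|a'|+|b'|=|z_\sigma|$, the functions $a',b'$ belong to the Hardy class $H^1$. The assertions are now standard properties of this class \cite[Ch.~2, 3]{Duren}.

(ii) Choose the sign of $\sigma$ so that $\Gamma_1$ is traversed counterclockwise. Let $z'$ be the derivative of the boundary values, and let $\rho=\dist(p_0,\Gamma_1)$. Almost everywhere on the boundary, $|z'|\ge1$ by \eqref{eq:ab}, and $\im(\overline{(z-z_0)}\,z')\ge\rho|z'|$ by convexity. As $z$ is uniformly continuous and the Poisson kernel concentrates, \eqref{eq:poisson} gives
\[
\im\big(\overline{(z-z_0)}\,z_\sigma\big)\ge\tfrac\rho2\,\mathcal P[|z'|]-o(1),\qquad |z_\sigma|\le\mathcal P[|z'|]+o(1),
\]
where $\mathcal P[|z'|]\ge1$. So $\im(\overline{(z-z_0)}\,e^{i\psi})\ge\rho/3$ in a thin collar. The sections there are therefore star-shaped and counterclockwise, and $\nu$ is a positive multiple of $n=(-ie^{i\psi},\sinh u)$. Finally,
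\[
\scal{X-p_0}{n}=\im\big(\overline{(z-z_0)}\,e^{i\psi}\big)-(\tau_1-\tau)\sinh u .
\]
The last term has modulus $(\tau_1-\tau)|z_\tau|$. It tends to zero uniformly, by the interior gradient estimate and the uniform continuity of $z$.
\end{proof}

\section{Support functions of homology classes}\label{sec:support}

We first treat smooth domains.

\begin{lemma}\label{lem:smooth}
Let $K\subset\R^3$ be a compact smooth $3$-manifold with boundary. Suppose that the principal curvatures of $\partial K$ with respect to the inner normal satisfy $k_1+k_2\ge H_0>0$. Then $h_\lambda$ is subharmonic in $\R^3\setminus0$ for every nonzero $\lambda\in H_1(K)$.
\end{lemma}

\begin{proof}
Write $h=h_\lambda$. We show that, at every direction, $h$ is supported from below by a trace-free quadratic function.

\emph{Step 1: uniform charts.} At $p\in\partial K$ take orthonormal coordinates $x_1,x_2,x_3$ centred at $p$, with $x_3$ along the inner normal and $x_1,x_2$ along principal directions, $k_1\ge k_2$. There is $r>0$, independent of $p$, such that inside the cube $[-r,r]^3$ the set $K$ is an epigraph $\{x_3\ge F(x_1,x_2)\}$ with
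\[
|F|<r,\qquad \big|F-\tfrac12(k_1x_1^2+k_2x_2^2)\big|\le\tfrac{H_0}6(x_1^2+x_2^2).
\]
Suppose that $k_2<0$, and put $k=k_1-H_0/3$. Then $k\ge 2H_0/3$ and $k_2-H_0/3\ge-k$, so
\begin{equation}\label{eq:F}
F\ge\tfrac k2(x_1^2-x_2^2).
\end{equation}
Put $\delta=\frac12\min\{r,H_0r^2/4\}$. By \eqref{eq:F}, $F>\delta$ when $|x_1|=r$ and $|x_2|\le r/2$. Fix $\alpha_0>0$ with $3\alpha_0\diam K<\delta$ and $\alpha_0<H_0r/3$.

\emph{Step 2: Morse theory.} Let $v_0$ be a unit vector such that $f_{v_0}$ is a Morse function on $\partial K$. By Sard's theorem such vectors are dense. The sets $K^c=K\cap\{f_{v_0}\le c\}$ change their homotopy type only at critical points where $v_0$ is the inner normal. At such a point a cell is attached, of dimension equal to the index. Since $k_1+k_2>0$, the index is $0$ or $1$. Hence
\begin{equation}\label{eq:inj}
H_1(K^c)\to H_1(K)\quad\text{is injective for every regular value }c.
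\end{equation}

The class $\lambda$ first appears at the level $c=h(v_0)$. So it is represented by a cycle $\gamma_0$ consisting of a chain in $K^{c-\eta}$, for a small $\eta>0$, and at least one of the $1$-cells attached at level $c$. Let $p$ be the critical point of such a cell. We use the coordinates of Step~1 at $p$, which changes $h$ by a linear function. Then $v_0=(0,0,1)$, $h(v_0)=0$ and $k_2<0$. We may take the cell to be a short arc of the curve $x_1=0$, $x_3=F$, and $\gamma_0\subset\{x_3\le0\}$.

\emph{Step 3: cuts that every competitor must cross.} Let $K_\delta=K\cap\{x_3<\delta\}$. For $|s|<r/2$ put
\[
C_s=K_\delta\cap[-r,r]^3\cap\{x_2=s\}.
\]
Define $\phi\colon K_\delta\to\R/r\mathbb Z$ by $\phi=s$ on $C_s$ and $\phi=r/2$ elsewhere. This map is continuous by the choice of $\delta$. By \eqref{eq:F}, $C_0$ meets $\{x_3\le0\}$ only at $p$. Thus $\gamma_0$ crosses $C_0$ exactly once, and $\phi$ has odd degree on $\gamma_0$.

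By \eqref{eq:inj}, every cycle in $K_\delta$ that represents $\lambda$ in $K$ is homologous to $\gamma_0$ in $K_\delta$. So it also has odd degree, and it meets every $C_s$.

\emph{Step 4: the lower bound.} Let $v=(\alpha_1,\alpha_2,1)$ with $|\alpha|\le\alpha_0$. Then $h(v)\le\alpha_0\diam K$. Hence in \eqref{eq:hdef} it suffices to use cycles on which $f_v<2\alpha_0\diam K$, and these lie in $K_\delta$. Each of them meets $C_s$ for $s=\alpha_2/k$; note that $|s|<r/2$. At the intersection point, by \eqref{eq:F},
\[
f_v\ \ge\ \alpha_1x_1+\alpha_2s+\tfrac k2(x_1^2-s^2)\ \ge\ \frac{\alpha_2^2-\alpha_1^2}{2k}.
\]
In the original coordinates this says that
\begin{equation}\label{eq:support}
h(v_0+\alpha)\ge\scal{p}{v_0+\alpha}+q(\alpha)\qquad\text{for }\alpha\perp v_0,\ |\alpha|\le\alpha_0,
\end{equation}
with equality at $\alpha=0$, where $q$ is a trace-free quadratic form on $v_0^\perp$. The point $p$ and the form $q$ are bounded, and $\alpha_0$ is fixed, independently of $v_0$. By compactness, \eqref{eq:support} holds at every unit vector $v_0$, for suitable $p$ and $q$.

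Let a $C^2$ function touch $h$ from above at $v_0$. By \eqref{eq:support}, its Hessian has nonnegative trace on $v_0^\perp$. Its second derivative along $v_0$ is also nonnegative, because $h$ is linear on rays. So its Laplacian at $v_0$ is nonnegative. By homogeneity the same holds at every point of $\R^3\setminus0$, and $h$ is subharmonic.
\end{proof}

\begin{lemma}\label{lem:exhaust}
Let $\Omega=W$ or $\Omega=E$. Every compact set $C\subset\Omega$ is contained in a manifold $K\subset\Omega$ as in Lemma~\ref{lem:smooth}.
\end{lemma}

\begin{proof}
Take a smooth proper function $g\ge0$ on the convex set $V$, with positive definite Hessian and with $g<\frac12$ on $C$. Let $\rho=\dist(\cdot,M)$. The set $\{g\le1\}$ stays away from $\partial M$. So for small $\delta$, the function $\rho$ is smooth on $\Omega\cap\{g\le1\}\cap\{\rho\le\delta\}$, with $\|D^2\rho\|\le c$ for a constant $c$ independent of $\delta$. On this set
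\[
\Delta\rho=-\frac{2\kappa^2\rho}{1-\kappa^2\rho^2}\le0,
\]
where $\pm\kappa$ are the principal curvatures at the nearest point of $M$.

Put $\chi(t)=Ne^{-1/(\delta-t)}$ for $t<\delta$ and $\chi(t)=0$ for $t\ge\delta$. Take $\delta<\dist(C,M)$ so small that $\chi''\ge c|\chi'|$ for $t\ge0$, and $N$ so large that $\chi(0)>1$. Since $D^2\rho(\nabla\rho,\cdot)=0$, the trace of the Hessian of $\chi(\rho)$ on the plane with unit normal $m$ is
\[
\chi''\big(1-\scal{m}{\nabla\rho}^2\big)+\chi'\big(\Delta\rho-D^2\rho(m,m)\big)\ \ge\ (\chi''-c|\chi'|)\big(1-\scal{m}{\nabla\rho}^2\big)\ \ge\ 0 .
\]
So the Hessian of $\chi(\rho)+g$ has positive trace on every plane. For a regular value $t\in(\frac12,1)$, the set $K=\Omega\cap\{\chi(\rho)+g\le t\}$ has the required properties.
\end{proof}

\begin{theorem}\label{thm:subharmonic}
For every nonzero class $\lambda$ in $H_1(W)$ or $H_1(E)$, the function $h_\lambda$ is subharmonic in $\R^3\setminus0$.
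\end{theorem}

\begin{proof}
Fix a cycle representing $\lambda$. By Lemma~\ref{lem:exhaust}, choose an increasing exhaustion $K_j$ of the domain, with $K_1$ containing this cycle. Let $\lambda_j\ne0$ be its class in $H_1(K_j)$. Every homology in the domain lies in some $K_j$, so $h_{\lambda_j}$ decreases to $h_\lambda$. Now apply Lemma~\ref{lem:smooth}.
\end{proof}

\begin{lemma}\label{lem:sphere}
Let $u_1,u_2\ge0$ be Lipschitz, positively $1$-homogeneous and subharmonic in $\R^3\setminus0$, with $u_1u_2=0$. If both vanish on the same nonempty open set, then one of them vanishes identically.
\end{lemma}

\begin{proof}
On $S^2$ we have $\Delta_Su_i+2u_i\ge0$. Testing with $u_i$ gives $\int|\nabla u_i|^2\le2\int u_i^2$. If neither function is zero, then $w=u_1/\!\int u_1-u_2/\!\int u_2$ is nonzero, has mean zero, and satisfies $\int|\nabla w|^2\le2\int w^2$. The first positive eigenvalue of $S^2$ is $2$, so $w$ is the restriction of a linear function. It therefore cannot vanish on an open set.
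\end{proof}

\section{Surfaces of genus one}\label{sec:genusone}

In this section we suppose that $M$ has genus one, so that $T$ is a torus. Let $\Gamma\in H_1(M^\circ)$ be the class of a section in either collar. The map $H_1(M^\circ)\to H_1(T)$ is onto, with kernel $\{0,\Gamma\}$. Pushing a cycle off $M^\circ$ along $-\nu$ or $\nu$ defines homomorphisms
\[
\alpha\mapsto\alpha^-\in H_1(W),\qquad \alpha\mapsto\alpha^+\in H_1(E).
\]
We have $\Gamma^-=0$, since a section in a collar bounds a flat disc in $W$.

\begin{lemma}\label{lem:classes}
There is a basis $A,B,\Gamma$ of $H_1(M^\circ)$ with $A\cdot B=1$ and $A^-=0$. For such a basis:
\begin{enumerate}[label=(\roman*)]
\item if $A\cdot B'=1$, then $(B')^-=B^-$;
\item the classes $A^+$ and $(A+\Gamma)^+$ both have linking number $1$ with $B^-$. In particular, these three classes are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\varepsilon$, the set $\overline W\cap\{\tau_0+\varepsilon\le\tau\le\tau_1-\varepsilon\}$ is a compact $3$-manifold bounded by a torus. By Poincar\'e--Lefschetz duality, some nonzero class of this torus bounds in the manifold. Represent it by a cycle $A$ on $M^\circ$, and choose $B$ with $A\cdot B=1$.

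In (i), $B'-B$ is a combination of $A$ and $\Gamma$, and $A^-=\Gamma^-=0$. For (ii), let $\alpha$ be $A$ or $A+\Gamma$. Modulo $2$,
\[
\lk(\alpha^+,B^-)=\lk(\alpha^+,B)=\lk(\alpha^-,B)+\alpha\cdot B=1,
\]
because $\alpha^-$ bounds in $W$, which is disjoint from $M$.
\end{proof}

We introduce four functions on $\R^3$:
\begin{gather*}
S_1=h_{A^+},\qquad S_2=h_{(A+\Gamma)^+},\qquad L(v)=-h_{B^-}(-v)=\sup_{\gamma\in B^-}\min_\gamma f_v,\\
m(v)=\inf\big\{c:\ \text{the image of $A$ in $H_1(T)$ has a representative in }T\cap\{f_v<c\}\big\}.
\end{gather*}
By Theorem~\ref{thm:subharmonic}, $S_1$ and $S_2$ are subharmonic and $L$ is superharmonic. The convexity of the boundary curves enters through the following identity.

\begin{proposition}\label{prop:duality}
We have $L=m=\min\{S_1,S_2\}$.
\end{proposition}

\begin{proof}
Fix $v\ne0$ and write $f=f_v$. Two cycles separated by a plane are unlinked. So Lemma~\ref{lem:classes}(ii) gives $L\le\min\{S_1,S_2\}$.

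\emph{Step 1: moving cycles off the discs.} Every cycle in $T\cap\{f<c\}$ is homologous in $T$ to a cycle in $M^\circ\cap\{f<c\}$. To see this, put the cycle in general position with respect to $\Gamma_0\cup\Gamma_1$, and discard its closed components inside the discs $\Omega_i$. Since $\Gamma_i$ is convex, the set $\Gamma_i\cap\{f<c\}$ is connected. So each arc crossing $\Omega_i$ can be replaced by a path in this set with the same endpoints. Finally, push the cycle slightly into $M^\circ$. The same holds for $\{f>c\}$.

\emph{Step 2: $\min\{S_1,S_2\}\le m$.} Let $c>m(v)$. By Step~1, $A$ or $A+\Gamma$ has a representative in $M^\circ\cap\{f<c\}$. Pushing it slightly into $E$ gives $\min\{S_1(v),S_2(v)\}\le c$.

\emph{Step 3: $m\le L$.} Let $c<c'<m(v)$. Cutting along a regular level of a smooth approximation of $f$, write $T=T'\cup T''$, where $T',T''$ are compact subsurfaces with common boundary, $f<c'$ on $T'$, and $f>c$ on $T''$. By Poincar\'e--Lefschetz duality, the image of $H_1(T')$ in $H_1(T)$ is the annihilator of the image of $H_1(T'')$.

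The class of $A$ is not in the first image. So $T''$ contains a cycle $B'$ with $A\cdot B'=1$. By Step~1 we may take $B'\subset M^\circ\cap\{f>c\}$. Pushing it slightly into $W$ and using Lemma~\ref{lem:classes}(i), we get $L(v)\ge c$.
\end{proof}

\begin{theorem}\label{thm:genusone}
Two convex Jordan curves in parallel planes bound no compact connected minimal surface of genus one.
\end{theorem}

\begin{proof}
Suppose that $M$ is such a surface. We show that $m$ is linear, and that this is impossible.

\emph{Step 1: nearly vertical directions.} Let $e=(0,0,1)$. Cycles in $W$ and $E$ are compact subsets of the open slab. So by Proposition~\ref{prop:duality},
\begin{equation}\label{eq:me}
\tau_0<L(e)=m(e)\le S_1(e)<\tau_1 .
\end{equation}
Represent $\Gamma^+$ by a cycle $\gamma$ in $E$ lying below the height $m(e)$. For $v$ near $e$ we have $\max_\gamma f_v<m(v)=\min\{S_1(v),S_2(v)\}$. Adding $\gamma$ interchanges the representatives of $A^+$ and $(A+\Gamma)^+$ without raising the maximum of $f_v$. Hence $S_1=S_2$ near $e$.

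\emph{Step 2: $m$ is linear.} By Proposition~\ref{prop:duality}, the subharmonic functions $S_1-L$ and $S_2-L$ are nonnegative, and their product is zero. By Step~1 both vanish near $e$. Lemma~\ref{lem:sphere} shows that $L=S_1$ everywhere or $L=S_2$ everywhere. In either case $m=L$ is both subharmonic and superharmonic in $\R^3\setminus0$. Being $1$-homogeneous, it has the form $m(v)=\scal{p_0}{v}$ for some $p_0\in\R^3$.

\emph{Step 3: contradiction.} By \eqref{eq:me}, for $v$ near $e$ the level set $T\cap\{f_v=m(v)\}$ is a compact subset of $M^\circ$. It contains a critical point of $f_v|_{M^\circ}$. Otherwise the gradient flow would push a representative of $A$ below the level $m(v)$.

Thus for every unit vector $v$ near $e$ there is a point of $M^\circ$ at which $\nu=\pm v$ and $\scal{X-p_0}{\nu}=0$. The zero set of the real-analytic function $\scal{X-p_0}{\nu}$ has a Gauss image of positive measure. It therefore has positive measure itself, and the function vanishes identically. So $X-p_0$ is tangent to $M$, and differentiating gives $d\nu(X-p_0)=0$. Hence $X=p_0$ wherever the curvature is nonzero, which is absurd.
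\end{proof}

\section{Reflection}\label{sec:reflection}

In this section and the next, the genus of $M$ is arbitrary, and both curves are symmetric with respect to the plane $y=0$. We show that $M$ consists of two graphs over this plane. The argument is Schoen's \cite{Schoen}. The following lemma, which we also use at $\Gamma_0$, replaces his assumptions on the boundary.

\begin{lemma}\label{lem:compare}
For small $\varepsilon>0$ the following holds. Let $K\subset\{\tau_1-\varepsilon\le\tau\le\tau_1\}$ be compact, with $K\cap\Pi_{\tau_1}\subset\Omega_1$. Suppose that near each point of $K\setminus\overline W$ the set $K$ is a smooth minimal surface without boundary. Then $K\subset\overline W$.
\end{lemma}

\begin{proof}
Take $p_0$ and a collar as in Lemma~\ref{lem:collar}(ii). Within the slab $\tau_1-\varepsilon\le\tau\le\tau_1$, a ray from $p_0$ starts in $\overline W$, leaves it when it first meets $M$, and does not return.

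Suppose that $K\not\subset\overline W$. Let $r\in(0,1)$ be the largest number such that $K_r=p_0+r(K-p_0)$ lies in $\overline W$. Then $K_r$ meets $M$. Each point of $K_r\cap M$ is the image of a point of $K\setminus\overline W$. So it lies in $M^\circ$, and $K_r$ coincides with $M$ near it by the maximum principle. Thus $K_r\cap M$ is a nonempty compact open subset of the connected noncompact surface $M^\circ$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:reflection}
The surface $M$ is symmetric with respect to the plane $y=0$, and:
\begin{enumerate}[label=(\roman*)]
\item $M^+=M^\circ\cap\{y>0\}$ is a graph over the domain $U=W\cap\{y=0\}$, and $\nu_y>0$ on $M^+$;
\item $\beta=M^\circ\cap\{y=0\}$ consists of a left arc $\beta_L$ and a right arc $\beta_R$, each joining $\Gamma_0$ to $\Gamma_1$, and of closed curves $\beta_1,\dots,\beta_k$, where $k\ge0$ is the genus of $M$. The domain $U$ is the region between the two arcs with $k$ disjoint closed Jordan domains, bounded by the $\beta_j$, removed.
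\end{enumerate}
\end{proposition}

\begin{proof}
Let $M_s^*$ be the reflection of $M\cap\{y\ge s\}$ in the plane $y=s$. Let $t\ge0$ be the least number such that $M_s^*\subset\overline W$ for all $s\ge t$. For $p\in M$ with $y(p)>t$, the segment from $p$ to its reflection in the plane $y=t$ lies in $\overline W$. Hence $\nu_y\ge0$ on $M^\circ\cap\{y>t\}$. The inequality is strict because the Gauss map is open. As $y$ has no local maximum on $M^\circ$, also $\nu_y\ge0$ on $M^\circ\cap\{y=t\}$.

\emph{Step 1: $t=0$.} Suppose that $t>0$. If $M_t^*$ touched $M^\circ$ at a point with $y<t$, or if $\nu_y$ vanished at a point of $M^\circ\cap\{y=t\}$, then $M^\circ$ would coincide locally with its reflection, by the maximum principle or the Hopf lemma. By analyticity, $M$ would be symmetric in the plane $y=t$. This is impossible, since $\Gamma_1$ cannot have two parallel planes of symmetry.

Fix $\varepsilon$ as in Lemma~\ref{lem:compare}. By the previous paragraph and compactness, for all $s>0$ close to $t$,
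\[
M_s^*\cap\{\tau_0+\varepsilon\le\tau\le\tau_1-\varepsilon\}\subset\overline W .
\]
Moreover, $M_s^*\cap\Pi_{\tau_i}\subset\Omega_i$ by convexity and symmetry, and $M_s^*\cap\{y=s\}\subset M$. So Lemma~\ref{lem:compare} applies to the two remaining parts of $M_s^*$ and gives $M_s^*\subset\overline W$. This contradicts the choice of $t$.

\emph{Step 2: proof of (i).} Step~1 also applies from the side $y<0$. So $\overline W$ contains the segment from each point of $M$ to its mirror image. Every point of $\overline W$ lies on such a segment. Hence $\overline W$ and $M$ are symmetric. Since $\nu_y>0$ on $M^+$, each line parallel to the $y$-axis meets $M^+$ at most once, and $M^+$ is a graph over $U$. The set $U$ is connected, being the projection of $W$.

\emph{Step 3: proof of (ii).} By symmetry, $M^\circ$ meets the plane $y=0$ orthogonally. Thus $\beta$ is a properly embedded analytic curve in the open strip, and it is the boundary of $U$ there. By Lemma~\ref{lem:collar}(ii) with $z_0$ real, each section in a collar meets $\beta$ exactly twice. So $\beta$ consists of two arcs and finitely many closed curves.

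If an arc had both ends on $\Gamma_1$, then together with the segment $\Omega_1\cap\{y=0\}$ it would enclose $U$. This is impossible, since $U$ approaches $\Pi_{\tau_0}$. The same applies to $\Gamma_0$. The description of $U$ follows. Finally, $M^\circ$ is the double of $U\cup\beta$ along $\beta$, so it has genus $k$.
\end{proof}

\section{Boundaries with a plane of symmetry}\label{sec:symmetric}

\subsection{The slit rectangle}
On $M^+$ we have $d\tau\ne0$. Since $\tau$ is even, its conjugate differential vanishes along $\beta$. So $\tau$ has a single-valued conjugate $\sigma$ on $M^+$, constant on each component of $\beta$. We choose $\sigma$ to increase with $x$ along the sections, with $\sigma=0$ on $\beta_L$. Denote its values on $\beta_R$ and $\beta_j$ by $w$ and $\sigma_j$.

On a horizontal line in the plane $y=0$, the function $\sigma$ increases strictly on each interval of $U$. It has equal values at the two ends of each gap between such intervals, since both ends lie on the same component of $\beta$. Therefore $\zeta=\sigma+i\tau$ maps $M^+$ conformally onto the rectangle $(0,w)\times(\tau_0,\tau_1)$ with $k$ disjoint vertical slits removed. The slit $\{\sigma_j\}\times\tau(\beta_j)$ corresponds to $\beta_j$. We orient $M^+$ by $\zeta$.

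In \eqref{eq:ab} we have $|\psi|<\pi/2$ on $M^+$. Along $\beta$, away from the isolated critical points of $\tau$, we have $\psi=\pm\pi/2$ and $d\zeta$ is imaginary. So the holomorphic forms $da$ and $db$ are real along $\beta$. Hence
\[
P=\im a,\qquad Q=\im b
\]
are single-valued on $M^+$ and constant on each component of $\beta$. We normalize them by $P-Q=y$. Then
\begin{equation}\label{eq:PQ}
P>Q,\quad P_\tau=\re a'>0,\quad Q_\tau=\re b'>0\ \text{ on }M^+,\qquad P=Q=c_j\ \text{ on }\beta_j .
\end{equation}
Here the $c_j$ are constants, and from now on $j$ runs over $L,R,1,\dots,k$. By Lemma~\ref{lem:collar}(i), $P$ and $Q$ are continuous on the closed rectangle.

Each horizontal side of the rectangle parametrizes the half $y\ge0$ of a convex curve, from left to right. So on these sides $\psi$ agrees a.e.\ with a nonincreasing function with values in $[-\pi/2,\pi/2]$, and
\begin{equation}\label{eq:sides}
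P_\sigma=\tfrac12e^u\sin\psi,\qquad Q_\sigma=-\tfrac12e^{-u}\sin\psi .
\end{equation}

Let $\ell_j$ be the length of $\beta_j$. Put
\[
\Delta_1=\re a(w+i\tau_1)-\re a(i\tau_1),\qquad \Delta_0=\re b(w+i\tau_0)-\re b(i\tau_0),
\]
where the branches are continuous along the respective sides.

\begin{lemma}\label{lem:lengths}
Orient $\beta$ as the boundary of $M^+$, with arclength $ds$. Then $da-db=ds$ along $\beta$, and
\begin{equation}\label{eq:lengths}
\sum_j\ell_j\le\Delta_0+\Delta_1 .
\end{equation}
\end{lemma}

\begin{proof}
The inner normal derivative of $y=\im(a-b)$ along $\beta$ equals $1$. So $da-db=ds$ by the Cauchy--Riemann equations. Since $da\,db=\frac14d\zeta^2\le0$, it follows that $da\ge0\ge db$ along $\beta$.

Apply Stokes' theorem to $d\re a$ and $d\re b$ between the heights $\tau_0+\varepsilon$ and $\tau_1-\varepsilon$, and let $\varepsilon\to0$. By Lemma~\ref{lem:collar}(i),
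\[
\Delta_1=\int_{\tau=\tau_0}\re a'\,d\sigma+\int_\beta da,\qquad
\Delta_0=\int_{\tau=\tau_1}\re b'\,d\sigma-\int_\beta db .
\]
Add these identities and use $\re a',\re b'\ge0$.
\end{proof}

\subsection{The boundary inequality}
Suppose from now on that $k\ge1$. By \eqref{eq:sides}, on each horizontal side $P$ first rises and then falls, while $Q$ first falls and then rises. By \eqref{eq:PQ}, both functions increase along vertical lines, strictly so off the slits. Hence, for $1\le j\le k$,
\begin{equation}\label{eq:between}
\min\{c_L,c_R\}\le P(\sigma_j,\tau_0)<c_j<Q(\sigma_j,\tau_1)\le\max\{c_L,c_R\}.
\end{equation}
The reflection $x\mapsto-x$ replaces $(a,b)$ by $(-\bar a,-\bar b)$ and interchanges $c_L$ and $c_R$. We may also add the same constant to $P$ and $Q$. So we can assume that
\[
c_L>c_1=0>c_R .
\]

On the top side, $Q$ decreases strictly while $\psi>0$, and is at most $c_R$ afterwards. So it has a unique zero $s_1$, and $\psi>0$ near $s_1$. Similarly, $P$ has a unique zero $s_0$ on the bottom side. Each function is positive to the left of its zero and negative to the right. By \eqref{eq:between}, $s_0<\sigma_1<s_1$.

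Consider the $1$-form
\[
\omega=P\,d\re b-Q\,d\re a .
\]
It is single-valued and smooth up to $\beta$, and it is closed, since $d\omega=\im(da\wedge db)=0$. By Lemma~\ref{lem:lengths},
\begin{equation}\label{eq:omegabeta}
\omega=-c_j\,ds\qquad\text{along }\beta_j .
\end{equation}
For $i=0,1$, let $I_i^-$ and $I_i^+$ be the integrals of $\omega$ along the side $\tau=\tau_i$ over $[0,s_i]$ and $[s_i,w]$, taken from left to right.

\begin{lemma}\label{lem:boundary}
We have
\[
\frac{I_1^+}{|c_R|}-\frac{I_1^-}{c_L}\ \ge\ \Delta_1,\qquad\qquad \frac{I_0^-}{c_L}-\frac{I_0^+}{|c_R|}\ \ge\ \Delta_0 .
\]
\end{lemma}

\begin{proof}
We regard all quantities as functions of $\sigma$ on the top side. Put $\psi_1=\psi(s_1+)\in(0,\pi/2]$. By \eqref{eq:sides}, $P\ge c_L>0$ on $[0,s_1]$. So there are $\alpha\in\R$ and $r>0$ with
\[
a(s_1)-\alpha=re^{i\psi_1}.
\]
Thus $\alpha$ is the point where a supporting line of the convex arc $a$ at $a(s_1)$ meets the real axis. Put $G=\im\big((a-\alpha)e^{-i\psi}\big)$. We claim that $G\ge0$ for $\sigma>s_1$ and $G\le0$ for $\sigma<s_1$.

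For $\sigma>s_1$,
\[
G(\sigma)=r\sin\big(\psi_1-\psi(\sigma)\big)+\int_{s_1}^\sigma|a'(s)|\sin\big(\psi(s)-\psi(\sigma)\big)\,ds\ \ge\ 0,
\]
since all the angles lie in $[0,\pi]$. For $\sigma<s_1$,
\[
\im\big((a(\sigma)-\alpha)e^{-i\psi_1}\big)=-\int_\sigma^{s_1}|a'(s)|\sin\big(\psi(s)-\psi_1\big)\,ds\ \le\ 0,
\]
while $\im(a(\sigma)-\alpha)=P(\sigma)>0$. Hence $0<\arg(a(\sigma)-\alpha)\le\psi_1\le\psi(\sigma)\le\pi/2$, which gives $G(\sigma)\le0$.

Now
\[
\omega=\im\big((a-\alpha)\,db\big)-d\big[(\re a-\alpha)Q\big]=\tfrac12e^{-u}G\,d\sigma-d\big[(\re a-\alpha)Q\big].
\]
Since $Q(0)=c_L$, $Q(s_1)=0$ and $Q(w)=c_R$, integration gives
\[
I_1^-\le c_L\big(\re a(0)-\alpha\big),\qquad I_1^+\ge|c_R|\big(\re a(w)-\alpha\big).
\]
Eliminating $\alpha$ yields the first inequality.

The rotation $(x,y,\tau)\mapsto(-x,y,-\tau)$ replaces $(a,b,\omega)$ by $(-b,-a,-\omega)$ and $(c_L,c_R)$ by $(-c_R,-c_L)$. It interchanges the horizontal sides and reverses their direction. So it replaces $(I_1^-,I_1^+,\Delta_1)$ by $(I_0^+,I_0^-,\Delta_0)$, and turns the first inequality into the second.
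\end{proof}

\subsection{Exclusion of handles}

\begin{theorem}\label{thm:symmetric}
Let $\Gamma_0,\Gamma_1$ be convex Jordan curves in horizontal planes with a common vertical plane of symmetry. Then every compact connected minimal surface bounded by $\Gamma_0\cup\Gamma_1$ is an annulus.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:reflection} we must show that $k=0$. Suppose that $k\ge1$, and keep the above notation. We cut the rectangle through the first slit, along a path on which $\omega$ has a sign.

\emph{Step 1: the cut.} Put
\[
\Lambda=\{\sigma\le\sigma_1,\ P>0\}\cup\{\sigma\ge\sigma_1,\ Q>0\}\ \subset\ M^+ .
\]
On the line $\sigma=\sigma_1$, both $P$ and $Q$ are positive above the first slit, and both are negative below it. Therefore $\Lambda$ is open, and its boundary in $M^+$ is
\[
C=\{\sigma<\sigma_1,\ P=0\}\cup\{\sigma>\sigma_1,\ Q=0\}.
\]
Orient $C$ as the boundary of $\Lambda$. On its first part $Q=-y$, and $d\re a=|da|$ by the Cauchy--Riemann equations, so $\omega=y\,|da|$. On its second part $P=y$, and likewise $\omega=y\,|db|$. Hence
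\[
J=\int_C\omega\ \ge\ 0 .
\]

\emph{Step 2: Stokes' theorem.} The set $\Lambda$ contains a neighbourhood in $M^+$ of each $\beta_j$ with $c_j>0$, and stays away from those with $c_j<0$. Along those with $c_j=0$, the form $\omega$ vanishes. Since $s_0<\sigma_1<s_1$, the set $\Lambda$ meets the side $\tau=\tau_i$ along $[0,s_i]$.

Between the heights $\tau_0+\varepsilon$ and $\tau_1-\varepsilon$, the set $C$ consists of finitely many analytic arcs, since $P$ and $Q$ are harmonic across $\beta$. Apply Stokes' theorem to $\omega$ on these parts of $\Lambda$ and of its complement, and let $\varepsilon\to0$. The horizontal integrals converge by Lemma~\ref{lem:collar}(i). By \eqref{eq:omegabeta} we obtain
\[
\sum_{c_j>0}c_j\ell_j=I_0^--I_1^-+J,\qquad \sum_{c_j<0}|c_j|\ell_j=I_1^+-I_0^++J .
\]

\emph{Step 3: conclusion.} Divide these identities by $c_L$ and $|c_R|$ respectively, and add them. By Lemmas~\ref{lem:boundary} and~\ref{lem:lengths},
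\[
\sum_{c_j>0}\frac{c_j}{c_L}\,\ell_j+\sum_{c_j<0}\frac{c_j}{c_R}\,\ell_j\ \ge\ \Delta_0+\Delta_1\ \ge\ \sum_j\ell_j .
\]
By \eqref{eq:between}, all the coefficients on the left are at most $1$. The term $\ell_1>0$ does not occur there, because $c_1=0$. This is a contradiction.
\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{corollary}\label{cor:circles}
A compact connected minimal surface bounded by two circles in parallel planes is a piece of a catenoid or of one of Riemann's examples.
\end{corollary}

\begin{proof}
A vertical plane through the two centres is a plane of symmetry, so the surface is an annulus by Theorem~\ref{thm:symmetric}. By Shiffman's theorem \cite{Shiffman}, its horizontal sections are circles. By Riemann's classification (see \cite{MP}), a nonplanar minimal surface foliated by circles in parallel planes lies in a catenoid or in one of Riemann's examples.
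\end{proof}

\begin{corollary}\label{cor:sections}
Let $M$ be a compact connected minimal surface bounded by two convex Jordan curves in horizontal planes. Suppose that $M$ has genus at most one, or that the curves have a common vertical plane of symmetry. Then every intermediate section of $M$ is a convex Jordan curve containing no segment.
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:genusone} and~\ref{thm:symmetric}, $M$ is an annulus, so its sections are convex Jordan curves \cite{Shiffman}. They contain no segments by \cite[Thm.~E]{Tkachev}, which states that the hulls of the sections of such an annulus have no edges.
\end{proof}

\begin{remark}
A plane of symmetry of $\Gamma_0\cup\Gamma_1$ is either vertical or the horizontal mid-plane, and the second case is the one treated by Ros \cite{Ros}. For smooth curves, MAC therefore holds as soon as the boundary has any plane of symmetry.
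\end{remark}

\begin{remark}
Theorem~\ref{thm:subharmonic} does not depend on the genus $g$, but the argument of Section~\ref{sec:genusone} does. In general the two classes $A$ and $A+\Gamma$ are replaced by $2^g$ classes $\alpha$ with $\alpha^-=0$ and $\alpha\cdot B=1$. For $g\ge2$ the sets on which the functions $h_{\alpha^+}-L$ are positive may overlap, and Lemma~\ref{lem:sphere} no longer applies. We leave this case open.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Duren} P.~L. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, New York, 1970.

\bibitem{EWW} T.~Ekholm, B.~White and D.~Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. (2) \textbf{155} (2002), 209--234.

\bibitem{FH} S.~Friedland and W.~K. Hayman, \emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, Comment. Math. Helv. \textbf{51} (1976), 133--161.

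\bibitem{GT} M.~Grossi and F.~Takahashi, \emph{Nonexistence of multi-bubble solutions to some elliptic equations on convex domains}, J. Funct. Anal. \textbf{259} (2010), 904--917.

\bibitem{HL} F.~R. Harvey and H.~B. Lawson, Jr., \emph{$p$-convexity, $p$-plurisubharmonicity and the Levi problem}, Indiana Univ. Math. J. \textbf{62} (2013), 149--169.

\bibitem{LR} F.~J. L\'opez and A.~Ros, \emph{On embedded complete minimal surfaces of genus zero}, J. Differential Geom. \textbf{33} (1991), 293--300.

\bibitem{Meeks} W.~H. Meeks III, \emph{Lectures on Plateau's problem}, IMPA, Rio de Janeiro, 1978.

\bibitem{MP} W.~H. Meeks III and J.~P\'erez, \emph{The Riemann minimal examples}, in: The legacy of Bernhard Riemann after one hundred and fifty years, International Press, 2016.

\bibitem{MW} W.~H. Meeks III and B.~White, \emph{Minimal surfaces bounded by convex curves in parallel planes}, Comment. Math. Helv. \textbf{66} (1991), 263--278.

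\bibitem{Nelli} B.~Nelli, \emph{An example of an immersed complete genus one minimal surface in $\R^3$ with two convex ends}, Comment. Math. Helv. \textbf{73} (1998), 298--305.

\bibitem{Ros} A.~Ros, \emph{Embedded minimal surfaces: forces, topology and symmetries}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 469--496.

\bibitem{Schoen} R.~Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem{Sha} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. \textbf{83} (1986), 437--447.

\bibitem{Shiffman} M.~Shiffman, \emph{On surfaces of stationary area bounded by two circles, or convex curves, in parallel planes}, Ann. of Math. (2) \textbf{63} (1956), 77--90.

\bibitem{Tkachev} V.~G. Tkachev, \emph{Support functions of sections of $p$-minimal tubes}, arXiv:2611.29625 (2026).

\bibitem{Traizet} M.~Traizet, \emph{On minimal surfaces bounded by two convex curves in parallel planes}, Comment. Math. Helv. \textbf{85} (2010), 39--71.

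\end{thebibliography}

\end{document}
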